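\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathpazo}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator*{\Ex}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\mathrm{val}^*}
\newcommand{\err}{\mathrm{err}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ens}[1]{\boldsymbol{#1}}

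\begin{document}

\title{Noise-tolerant self-testing by parallel repetition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study self-testing under parallel repetition. Known self-tests for $n$ EPR pairs require the noise on each pair to vanish as $n$ grows. Arnon-Friedman and Yuen asked whether a self-test can tolerate a constant noise rate and, concretely, what the near-optimal strategies for the threshold CHSH game are.

We answer this question. If two players win an expected $\cos^2(\pi/8)-\eps$ fraction of $n$ parallel CHSH games, then one pair of local isometries extracts $n$ pairs of qubits whose average infidelity with an EPR pair is $O(\eps\log^4(1/\eps))$. The players' measurements are ideal up to the same average error. The bound is independent of $n$ and optimal up to the logarithmic factor. More generally, we prove such a theorem for every robustly rigid game with a connected question distribution, for any number of players. As a consequence, the threshold CHSH game certifies distillable entanglement at a rate that tends to the optimum as the noise tends to zero.

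The proof carries over to quantum states an idea of Dinur, Harsha, Venkat and Yuen: expansion, applied to square roots of conditional distributions, produces a single object that does not depend on the questions. The GHZ game shows that connectivity cannot be dropped.
\end{abstract}

\section{Introduction and Results}

This paper is about games played with entanglement, and what winning them reveals about the players. In a $k$-player game $G$, questions $x=(x^1,\ldots,x^k)$ are drawn from a distribution $\mu$. Player $t$ sees only $x^t$, measures their share of an entangled state, and returns an answer $a^t$. The team receives a payoff $w(x,a)\in[0,1]$. The supremum of the expected payoff is the \emph{entangled value} $\val(G)$. Some games are \emph{rigid}, or \emph{self-tests}: up to local isometries, every near-optimal strategy is close to one reference strategy. The basic example is the CHSH game, which has value $\cos^2(\pi/8)$ and certifies one EPR pair.

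To certify $n$ copies of the reference state, the natural test is the parallel repetition $G^{\otimes n}$. The referee draws $n$ independent question tuples, and each player receives $n$ questions at once and returns $n$ answers. The \emph{score} is the average of the $n$ payoffs. Nothing forces the players to use a separate subsystem for each coordinate, so a self-testing theorem has to find these subsystems. The following result of Coladangelo~\cite{Col17} is typical of what is known (see also~\cite{CN16,McK17}, and~\cite{RUV13} for sequential games).

\begin{theorem}[Parallel self-testing with vanishing noise]
If each of $n$ parallel CHSH games is won with probability at least $\cos^2(\pi/8)-\eps$, then, up to local isometries, the state is within $O(n^{3/2}\sqrt{\eps})$ of $n$ EPR pairs tensored with an auxiliary state.
\end{theorem}

What happens if every pair suffers a small but constant amount of noise? Then $\eps$ is a constant, and the theorem says nothing for large $n$. Natarajan and Vidick~\cite{NV17} designed a different test whose robustness is independent of $n$. That test certifies global closeness to $n$ EPR pairs, so it does not accept independently noisy pairs with high probability.

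Arnon-Friedman and Yuen~\cite{AY18} drew attention to this difference between robustness and \emph{noise tolerance}. They studied the \emph{threshold game}, which accepts when the score is at least $\val(G)-\eps$. When this threshold exceeds the classical value, they showed that passing with probability $\kappa\ge e^{-c_1n}$ requires entanglement of formation at least $c_2\kappa^2n$, for small constants $c_1,c_2$. They left open whether there is a noise-tolerant self-test for a growing number of EPR pairs, and proposed characterizing the near-optimal strategies for the threshold CHSH game. They also asked whether the threshold game certifies distillable entanglement, and whether the dependence on $\kappa$ can be improved. These are problems 4, 3 and 2 in their list.

The other related results we know of assume more structure or certify less. Distillable entanglement can be certified under constant noise when the games are played one after another~\cite{AB19}, and the recent rigidity framework of~\cite{AKT26} is also sequential. Size-independent robustness is known for the $n$-qubit GHZ state~\cite{CZSZ26}, where the subsystems belong to separate parties. For parallel games, secret key can be certified at a small constant rate~\cite{JMS20,JK21}, without identifying the state.

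We show that parallel repetition is itself a noise-tolerant self-test. Our starting point is the work of Dinur, Harsha, Venkat and Yuen~\cite{DHVY17} on the classical value of repeated games. They consider a family of conditional distributions indexed by the questions. Information theory shows that neighboring members are close. A Poincar\'e inequality, applied to their square roots, then shows that the members are close on average to one global distribution. We use the same idea for conditional \emph{states}. The global object it produces is a measurement that reads many coordinates at once and barely disturbs the others. Repeating this measurement coherently moves the hidden qubits into $n$ separate registers.

\paragraph*{Why ask for a single isometry?}
Rigidity of $G$ already locates an approximate qubit for each coordinate separately. These qubits might overlap: $n$ qubits that pairwise commute up to a constant error fit in a space of dimension $\mathrm{poly}(n)$~\cite{CRSV17}, and this defeats a natural test based on pairs of coordinates~\cite{CRSV18}. A single isometry shows that the players really hold $n$ systems, each with a low error rate. Results about noisy pairs, such as entanglement distillation, then apply directly.

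\subsection{Notation}

Superscripts index players and subscripts index coordinates. Player $t$ has finite question and answer sets $\X^t$ and $\A^t$. The marginal of $\mu$ on $\X^t$ is $\nu^t$, which we assume has full support. We write $x^{-t}$ for the questions of the other players. The game is \emph{free} if $\mu=\nu^1\times\cdots\times\nu^k$.

All Hilbert spaces are finite dimensional. A \emph{strategy} $\cS=(\psi,M)$ consists of a unit vector $\psi\in\cH^1\otimes\cdots\otimes\cH^k\otimes E$ and, for each player $t$ and question $s$, a projective measurement $(M^t_{s,a})_a$ on $\cH^t$. The environment $E$ belongs to no player, so mixed states are allowed. General measurements can be made projective by a local Naimark dilation. The \emph{deficit} of a strategy is $\val(G)$ minus its expected payoff, or minus its expected score in the case of $G^{\otimes n}$.

Given a strategy for $G^{\otimes n}$, a coordinate $i$, and questions $z$ for all other coordinates, let $\cS_{i,z}=(\psi,M_{i,z})$ be the following strategy for $G$. Player $t$ places their question in position $i$, fills the other positions with $z^t$, and returns the $i$th answer. Expectations over $i$ are uniform, and $z$ has distribution $\mu^{\otimes(n-1)}$.

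We use $H$, $I$ and $D$ for von Neumann entropy, mutual information and relative entropy. Logarithms are natural unless we speak of bits. The norm $\|\cdot\|$ is the Euclidean norm for vectors and the Hilbert--Schmidt norm for matrices. We write $u\approx_\gamma v$ for $\|u-v\|=O(\gamma)$. Implied constants may depend on $G$, on its reference strategy, and on implied constants in hypotheses. They never depend on $n$ or on the strategy under analysis.

\subsection{Our results}

Fix $k\ge2$. A \emph{reference strategy} is an optimal strategy $(\phi,P)$, with $\phi\in Q^1\otimes\cdots\otimes Q^k$, such that for every $t$ the reduced state of $\phi$ on $Q^t$ is invertible and only scalars commute with all the $P^t_{s,a}$. For a strategy $\cS=(\psi,M)$ and isometries $V^t:\cH^t\to Q^t\otimes J^t$, put $V=\bigotimes_tV^t$ and
\[
\err(\cS,V)=\|(\Id-\phi\phi^*)V\psi\|^2+\sum_{t,s,a}\|(V^tM^t_{s,a}-P^t_{s,a}V^t)\psi\|^2 .
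\]
The first term is the infidelity of the extracted state. The bound $\err(\cS,V)=O(\gamma^2)$ is equivalent to the usual self-testing conclusion, that for some unit vector $\xi$,
\begin{equation}\label{eq:usual}
V\psi\approx_\gamma\phi\otimes\xi,\qquad VM^t_{s,a}\psi\approx_\gamma(P^t_{s,a}\phi)\otimes\xi\quad\text{for all }t,s,a.
\end{equation}

\begin{definition}[Rigid game]
Let $f:[0,\infty)\to[0,\infty)$ be continuous, concave and nondecreasing, with $f(0)=0$ and $f(\eps)\ge\eps$. A game with a reference strategy is \textbf{$f$-rigid} if every strategy $\cS$ with trivial environment and deficit $\eps$ has local isometries $V$ with $\err(\cS,V)\le f(\eps)$.
\end{definition}

\begin{definition}[Connected game]\label{def:conn}
The \textbf{walk of player $t$} moves from $s\in\X^t$ by sampling $x^{-t}$ from $\mu$ given $x^t=s$, and then resampling $x^t$ given $x^{-t}$. The game is \textbf{connected} if every player's walk is irreducible.
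\end{definition}

This property is called playerwise connectivity in~\cite{GHMRZ22}, and it is implied by connectivity in the sense of~\cite{DHVY17}. For two players it says that the bipartite question graph is connected. Free games are connected.

When each $V^t$ has $n$ output registers $Q^t_1,\ldots,Q^t_n$, we write $\err_i$ for the error computed with the registers $Q^1_i,\ldots,Q^k_i$, counting all other outputs as part of $J^t$. Our main result says that rigidity survives parallel repetition, with no dependence on the number of repetitions.

\begin{theorem}[Main theorem]\label{thm:main}
Let $G$ be connected and $f$-rigid, let $\eps>0$, and suppose that $\eta=f(\eps)\le1/2$. For every $n$ and every strategy for $G^{\otimes n}$ with deficit at most $\eps$, there are isometries
\[
V^t:\cH^t\to Q^t_1\otimes\cdots\otimes Q^t_n\otimes J^t\qquad(t\in[k])
\]
such that
\[
\Ex_{i,z}\ \err_i(\cS_{i,z},V)=O\big(\eta\log^4(1/\eta)\big).
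\]
\end{theorem}

The isometries do not depend on $i$ or $z$, and they do not touch the environment. Conversely, average error $\delta$ implies deficit $O(\sqrt\delta)$. So the theorem characterizes near-optimal strategies, uniformly in $n$.

It also gives a noise-tolerant test. Independent copies of a strategy with deficit $\eps/2$ pass the threshold game with probability at least $1-e^{-\eps^2n/2}$. Any strategy that passes with probability $1-\eps$ has deficit at most $2\eps$, so Theorem~\ref{thm:main} applies to it.

A strategy that passes only rarely may be a mixture of good and bad strategies. For free games, a little communication isolates the good part.

\begin{theorem}[Small passing probability]\label{thm:threshold}
Let $G$ be free and $f$-rigid, let $\eps>0$, and suppose that $\eta=f(\eps)\le1/2$. Suppose a strategy for $G^{\otimes n}$ scores at least $\val(G)-\eps$ with probability $\kappa$. Then there is a protocol on one copy of its state, using local operations, shared randomness and $O(\eps^2n)$ bits of classical communication, that declares success with probability at least
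\[
\kappa-5\eps^{-1}e^{-\eps^4n}.
\]
On success it outputs registers $Q^t_i$ such that the infidelity of $Q^1_i\cdots Q^k_i$ with $\phi$, averaged over $i\in[n]$, is $O(\eta\log^4(1/\eta))$.
\end{theorem}

For the CHSH family we obtain the following.

\begin{corollary}\label{cor}
Let $\eps>0$ be smaller than a suitable constant, and let $n\ge1$.
\begin{enumerate}
\item (Entangled pairs.) For CHSH, both theorems hold with error $O(\eps\log^4(1/\eps))$. The same is true for every tilted CHSH game. Hence every pure entangled two-qubit state has a noise-tolerant parallel self-test.
\item (Distillable entanglement.) If a state wins at least a $\cos^2(\pi/8)-\eps$ fraction of $n$ parallel CHSH games with probability $\kappa$, then its distillable entanglement, in ebits, is at least
\[
\big(\kappa-5\eps^{-1}e^{-\eps^4n}\big)\big(1-O(\eps\log^5(1/\eps))\big)\,n .
\]
\item (Randomness.) In any strategy for $\mathrm{CHSH}^{\otimes n}$ with deficit at most $\eps$, the first player's answers have at least $(1-O(\eps\log^5(1/\eps)))\,n$ bits of von Neumann entropy, conditioned on all questions and on the environment.
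\end{enumerate}
\end{corollary}

\noindent Appendix~\ref{sec:cor} contains the proof. Item 1 answers problem 4 of~\cite{AY18}, and item 2 answers problems 2 and 3 for CHSH at small constant noise.

\begin{remark}
The bounds are nearly optimal. Mix $n$ EPR pairs with a product state of weight $\eps$. The deficit is at most $\eps$, and every locally extracted pair has infidelity at least $\eps/2$. If the EPR pairs have weight $\kappa$ instead, the passing probability is at least $\kappa-e^{-2\eps^2n}$, while the entanglement of formation is at most $\kappa n$.
\end{remark}

\paragraph*{A comment about scope.}
We do not optimize the tolerated noise rate, whereas the weaker conclusion of~\cite{AY18} holds all the way down to the classical value. Our isometries depend on the state, and we do not claim that they are efficient. Item 3 is an entropy bound, not a composable security statement.

\paragraph*{A rigid game whose repetition is not rigid.}
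In the GHZ game, three players receive uniformly random bits of even parity, and the parity of their answers must equal the OR of their questions. This game is robustly rigid~\cite{MS13}, but it is not connected. For $n\ge2$, let each player follow the reference strategy in every coordinate, and then add their question in coordinate $i+1$ to their answer in coordinate $i$ (cyclically, and modulo 2). The three added bits have even parity, so the deficit is zero. However, as $z$ varies, $M^t_{i,z;s,a}\psi$ takes two equally likely values at distance $1$ from each other. The average error is therefore at least $1/4$ for every $V$.

This obstacle lies in the question distribution, and not in the state being certified. Any rigid game can be made free by asking uniformly random questions and using the payoff $\mu(x)w(x,a)$. This only multiplies the expected payoff of every strategy by a fixed constant, so both theorems apply to the new game. We leave one quantitative problem open.

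\begin{question}
For the CHSH game, does Theorem~\ref{thm:main} hold with error $O(\eps)$?
\end{question}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Proof outline}

The usual approach swaps the $n$ qubits out one at a time. Each swap slightly disturbs the remaining qubits, and the errors add up to a power of $n$. Our extraction has only $O(\log^2(1/\eta))$ steps, each acting on many coordinates.

Fix a player, and let $R$ be everything that this player does not hold. Suppose the player draws $n$ questions and measures. We keep only part of the result: in each coordinate we keep the question and the answer, the question alone, or nothing. This partial record $C$ plays the role of the dependency-breaking variable of Raz and Holenstein~\cite{Raz98,Hol09}. An entropy calculation lets us choose the erasure rates so that $R$ and $C_{-i}$, the record outside coordinate $i$, say almost nothing about the $i$th question.

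Next we take square roots of the conditional states of $R$ and apply a Poincar\'e inequality, following~\cite{DHVY17}. It shows that each conditional state is close to an ideal state for coordinate $i$, tensored with a global factor that does not depend on the $i$th question or answer. The square roots define a coherent measurement that preserves the player's reduced state, so it can be repeated. After enough repetitions, the $i$th entries of the records contain the $i$th hidden system. Different coordinates occupy different registers by construction, and we decode each of them separately.

A second Poincar\'e inequality, for the walks of Definition~\ref{def:conn}, shows that the measurements in coordinate $i$ hardly depend on the other questions. This is the only use of connectivity.

Several other ingredients have precedents. Square-root purifications appear in quantum parallel repetition~\cite{BVY17}. Differentiating an entropy with respect to an erasure rate is familiar from coding theory~\cite{AKB04}. Recovering a system from the records of a mixing channel uses the decoupling principle~\cite{SW02}, much as in~\cite{BG07}.

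\subsection{Square roots and single games}

For positive semidefinite $\alpha,\beta$, the \emph{Hellinger distance} is $\dist(\alpha,\beta)=\|\alpha^{1/2}-\beta^{1/2}\|$. Its square is additive over direct sums. We use four standard facts.

\begin{enumerate}
\item[(D1)] For states, $\dist(\alpha,\beta)^2\le D(\alpha\|\beta)$ and $\dist(\alpha,\beta)^2\le\|\alpha-\beta\|_1$. The first bound follows from~\eqref{eq:NS} below. The second is the Powers--St{\o}rmer inequality.
\item[(D2)] For matrices of the same shape, $\dist(YY^*,ZZ^*)\le\sqrt2\,\|Y-Z\|$~\cite{AY81}. Equivalently, reduced states of vectors $u,v$ are at distance at most $\sqrt2\,\|u-v\|$.
\item[(D3)] If $\mathcal N(\cdot)=\sum_jK_j\cdot K_j^*$ and $\sum_jK_j^*K_j\le b\Id$, then $\dist(\mathcal N\alpha,\mathcal N\beta)\le\sqrt{2b}\,\dist(\alpha,\beta)$. This is (D2) for the block rows $(K_j\alpha^{1/2})_j$ and $(K_j\beta^{1/2})_j$.
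\item[(D4)] If $u\in\cH\otimes R$ and $v\in\cH'\otimes R$ have reduced states $\alpha,\beta$ on $R$, and $\dim\cH\le\dim\cH'$, then some isometry $Z:\cH\to\cH'$ has $\|Zu-v\|\le\dist(\alpha,\beta)$. This follows from Uhlmann's theorem.
\end{enumerate}

Let $\alpha=\sum_j\alpha_je_je_j^*$ and $\beta=\sum_l\beta_lg_lg_l^*$ be spectral decompositions of two states on the support of $\beta$. Following Nussbaum and Szko{\l}a~\cite{NS09}, let $r$ equal $\alpha_j/\beta_l$ with probability $\beta_l|\langle e_j,g_l\rangle|^2$. Direct expansion gives
\begin{equation}\label{eq:NS}
D(\alpha\|\beta)=\Ex[r\log r-r+1],\qquad \dist(\alpha,\beta)^2=\Ex(\sqrt r-1)^2,\qquad \tr(\alpha^2\beta^{-1})=\Ex r^2 .
\end{equation}
We need a partial converse to (D1) that does not depend on the dimension of the larger system. Similar inequalities appear in~\cite{FO24}.

\begin{lemma}\label{lem:MI}
Let $\tau$ be a state on $F_0\otimes F$, where $b=\dim F_0$ is a constant. For every state $\Theta$ on $F_0$ and every $0<\eta\le1/2$,
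\[
I(F_0;F)_\tau\le O(\log(1/\eta))\cdot\big(\dist(\tau,\Theta\otimes\tau_F)^2+\eta\big).
\]
\end{lemma}

\begin{proof}
Put $\beta=((1-\eta)\Theta+\eta\Id/b)\otimes\tau_F$. Since $\beta$ is a product state, $I(F_0;F)\le D(\tau\|\beta)$. By (D1), $\dist(\tau,\beta)^2\le2\dist(\tau,\Theta\otimes\tau_F)^2+4\eta$. Averaging over the $b^2$ Weyl operators on $F_0$ shows that $\tau\le b\,\Id\otimes\tau_F\le(b^2/\eta)\beta$. Hence $\tau^{1/2}\beta^{-1}\tau^{1/2}\le(b^2/\eta)\Id$, and $\tr(\tau^2\beta^{-1})\le b^2/\eta$.

Let $u=b^2/\eta^2\ge4$. We bound $r\log r-r+1$ in three ranges. For $r\le4$ it is at most $(r-1)^2\le9(\sqrt r-1)^2$. For $4\le r\le u$ it is at most $r\log u\le4(\sqrt r-1)^2\log u$. For $r\ge u$ it is at most $r^2(\log u)/u$. So~\eqref{eq:NS} gives $D(\tau\|\beta)\le(9\,\dist(\tau,\beta)^2+\eta)\log u$.
\end{proof}

We next collect consequences of rigidity for one game. For each $t$, use a Schmidt basis of $Q^t$ to write $\phi$ as the image of
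\[
\varphi^t=\sum_j\sqrt{\sigma^t_j}\,|j\rangle|j\rangle\in B^t\otimes Q^t
\]
under an isometry from $B^t\cong Q^t$ into $\bigotimes_{t'\ne t}Q^{t'}$. Let $\sigma^t=\mathrm{diag}(\sigma^t_j)$, which is invertible. Let $\Pi^t_{s,a}$ be the transpose of $P^t_{s,a}$, acting on $B^t$. Then
\begin{equation}\label{eq:mirror}
P^t_{s,a}\varphi^t=T^t_{s,a}\varphi^t,\qquad\text{where } T^t_{s,a}=(\sigma^t)^{1/2}\,\Pi^t_{s,a}\,(\sigma^t)^{-1/2}\text{ acts on }B^t.
\end{equation}
Write $R^t=\bigotimes_{t'\ne t}\cH^{t'}\otimes E$. The next proof uses the standard self-testing device of moving operators between players.

\begin{lemma}\label{lem:single}
Let $G$ be $f$-rigid, let $\cS=(\psi,M)$ be a strategy for $G$ with deficit $\eps$, and put $\gamma=\sqrt{f(\eps)}$.
\begin{enumerate}
\item[(a)] For each $t$ there are isometries $V_0:\cH^t\to Q^t\otimes J$ and $W:R^t\to B^t\otimes R'$, and a unit vector $\xi$, such that for all $s,a$,
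\[
(V_0\otimes W)M^t_{s,a}\psi\approx_\gamma(P^t_{s,a}\varphi^t)\otimes\xi,\qquad WM^t_{s,a}\psi\approx_\gamma T^t_{s,a}W\psi .
\]
\item[(b)] We have $M^t_{s,a}\psi\approx_\gamma r^t_{s,a}(M)\psi$, where $r^t_{s,a}$ is a noncommutative polynomial in the projections of the players other than $t$. The polynomial depends only on the reference strategy.
\item[(c)] If local isometries $V^t$ satisfy $\|(V^tM^t_{s,a}-P^t_{s,a}V^t)\psi\|\le\beta$ for all $t,s,a$, then $\err(\cS,V)=O(\beta^2+\gamma^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), give $E$ to a player other than $t$ and apply~\eqref{eq:usual}. Follow the other players' isometries by a fixed isometry on $\bigotimes_{t'\ne t}Q^{t'}$ that takes $\phi$ to $\varphi^t\otimes|0\rangle$. This gives the first relation, and also $(V_0\otimes W)\psi\approx_\gamma\varphi^t\otimes\xi$. Combining the two with~\eqref{eq:mirror} and removing the isometry $V_0$ gives the second relation.

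For (b) and (c) we may absorb $E$ into $\cH^1$. Let $V$ be as in (c). We claim that for every fixed polynomial $r$,
\begin{equation}\label{eq:poly}
V\,r(M)\psi\approx_{\beta+\gamma}r(P)\,V\psi .
\end{equation}
Let $M_0,\ldots,M_l$ be projections of player $t$, with reference counterparts $P_0,\ldots,P_l$. By (a), $M_j\psi\approx_\gamma N_j\psi$, where $N_j=W^*T_jW$ acts on the other players and has bounded operator norm. Therefore $M_1\cdots M_l\psi\approx_\gamma N_l\cdots N_1\psi$, and
\[
(V^tM_0-P_0V^t)M_1\cdots M_l\psi\ \approx_\gamma\ N_l\cdots N_1(V^tM_0-P_0V^t)\psi\ \approx_\beta\ 0 .
\]
By induction on $l$, $V^tM_0\cdots M_l\psi\approx_{\beta+\gamma}P_0\cdots P_lV^t\psi$. For a monomial involving several players, make this replacement one player at a time. The other factors are contractions on different spaces, so the errors add. This proves~\eqref{eq:poly}.

Apply~\eqref{eq:poly} to the isometries given by rigidity. It shows that $r(P)\phi=0$ implies $r(M)\psi\approx_\gamma0$. By the double commutant theorem, the reference projections of each player generate all operators on that player's space. So by~\eqref{eq:mirror} there is a polynomial in the other players' projections with $(P^t_{s,a}-r^t_{s,a}(P))\phi=0$, which gives (b). For (c), choose $r$ with $r(P)=\Id-\phi\phi^*$. Then $r(M)\psi\approx_\gamma0$, and~\eqref{eq:poly} gives $(\Id-\phi\phi^*)V\psi\approx_{\beta+\gamma}0$.
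\end{proof}

\subsection{Dependency-breaking variables}\label{sec:dep}

In this subsection and the next we fix a player and omit the superscript $t$. In the reference strategy, the joint state of this player's question, their answer, and $B$ is
\[
\Theta=\bigoplus_{s,a}\nu(s)\,\sigma_{s,a},\qquad \sigma_{s,a}=\sigma^{1/2}\Pi_{s,a}\sigma^{1/2}.
\]
The core of the paper is the following statement about one player.

\begin{proposition}[Simultaneous extraction]\label{prop:extract}
Let $0<\eta\le1/2$. Let $\rho$ be a state on $XAR$, where $X\in\X^n$ and $A\in\A^n$ are classical. For each $i$, let $W_i:R\to B\otimes R_i$ be an isometry, and let $\Theta_i$ be the state of $X_iA_iB$ after $W_i$ is applied. Suppose that
\[
D(\rho_{XR}\,\|\,\nu^{\otimes n}\otimes\rho_R)=O(\eta n),\qquad \Ex_i\dist(\Theta_i,\Theta)^2=O(\eta).
\]
Then for every purification $\psi\in\cH\otimes R$ of $\rho_R$ there is an isometry $V:\cH\to Q_1\otimes\cdots\otimes Q_n\otimes J$ with
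\[
\Ex_i\big\|(\Id-\varphi\varphi^*)_{BQ_i}(V\otimes W_i)\psi\big\|^2=O\big(\eta\log^4(1/\eta)\big).
\]
\end{proposition}

No relation between the different $W_i$ is assumed. We begin with the Poincar\'e argument for square roots. It says that a system $F$ which, together with $B$, reveals little about the question is almost independent of the question, the answer and $B$.

\begin{lemma}\label{lem:factor}
Let $\tau$ be a state on $X_0A_0BF$, where $X_0\in\X$ and $A_0\in\A$ are classical. Then $\dist(\tau,\Theta\otimes\tau_F)=O(\gamma)$, where
\[
\gamma=\dist(\tau_{X_0A_0B},\Theta)+\dist(\tau_{X_0BF},\nu\otimes\tau_{BF}).
\]
\end{lemma}

\begin{proof}
Write $\tau=\bigoplus_{s,a}\nu(s)\tau_{s,a}$. Put $\tilde\tau_{s,a}=\sigma^{-1/2}\tau_{s,a}\sigma^{-1/2}$ and $\tilde\tau=\sigma^{-1/2}\tau_{BF}\sigma^{-1/2}$. By (D3), for all $s,a$,
\begin{equation}\label{eq:tilde}
\dist(\tr_F\tilde\tau_{s,a},\Pi_{s,a})=O(\gamma),\qquad \dist\Big(\sum_{a'}\tilde\tau_{s,a'},\,\tilde\tau\Big)=O(\gamma).
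\end{equation}
The first bound gives
\[
\|(\Id-\Pi_{s,a})\tilde\tau_{s,a}^{1/2}\|=\big\|(\Id-\Pi_{s,a})\big((\tr_F\tilde\tau_{s,a})^{1/2}-\Pi_{s,a}\big)\big\|=O(\gamma).
\]
So $\tilde\tau_{s,a}^{1/2}\approx_\gamma Y_{s,a}:=\Pi_{s,a}\tilde\tau_{s,a}^{1/2}\Pi_{s,a}$. For fixed $s$ the $Y_{s,a}$ are positive and have orthogonal supports. Hence $Y_s:=\sum_aY_{s,a}$ is the square root of $\sum_aY_{s,a}^2$. Applying (D3) to the sum over $a$, and then the second bound in~\eqref{eq:tilde}, we get
\[
Y_s\approx_\gamma Y:=\tilde\tau^{1/2}\qquad\text{for every }s.
\]
Since $Y_s$ commutes with $\Pi_{s,a}$, it follows that $\|[Y,\Pi_{s,a}]\|=O(\gamma)$ for all $s,a$.

On operators on $B$, the quadratic form $Z\mapsto\sum_{s,a}\|[Z,\Pi_{s,a}]\|^2$ vanishes only on scalars. It is therefore at least $\lambda_0\|Z\|^2$ on traceless operators, for some constant $\lambda_0>0$. Write $Y$ in blocks indexed by a basis of $F$, and apply this to the traceless part of each block. With $Y_F=\tr_BY/\dim B\ge0$, we obtain
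\[
\|Y-\Id\otimes Y_F\|^2\le\frac1{\lambda_0}\sum_{s,a}\|[Y,\Pi_{s,a}]\|^2=O(\gamma^2).
\]
Thus $\tilde\tau_{s,a}^{1/2}\approx_\gamma\Pi_{s,a}Y_s\approx_\gamma\Pi_{s,a}\otimes Y_F$, that is, $\dist(\tilde\tau_{s,a},\Pi_{s,a}\otimes Y_F^2)=O(\gamma)$. Conjugating by $\sigma^{1/2}$ and using (D3) gives $\dist(\tau,\Theta\otimes Y_F^2)=O(\gamma)$. A partial trace gives $\dist(\tau_F,Y_F^2)=O(\gamma)$, and the triangle inequality finishes the proof.
\end{proof}

Now assume the hypotheses of Proposition~\ref{prop:extract}. For $0\le p\le q\le1$, define $C=(C_1,\ldots,C_n)$ using independent coins in each coordinate:
\[
C_j=\begin{cases}(X_j,A_j)&\text{with probability }p,\\ X_j&\text{with probability }q-p,\\ \bot&\text{with probability }1-q.\end{cases}
\]
Let $\rho_c$ be the subnormalized state of $R$ on the event $C=c$, so that $\sum_c\rho_c=\rho_R$. The same erasure, applied to $\Theta$, gives the operators
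\[
\hat\sigma_{(s,a)}=p\,\nu(s)\,\sigma_{s,a},\qquad \hat\sigma_s=(q-p)\,\nu(s)\,\sigma,\qquad \hat\sigma_\bot=(1-q)\,\sigma .
\]

\begin{lemma}\label{lem:rates}
There are $p\le1/4$ and $q\in[p,1]$, with $1/p=O(\log(1/\eta))$, for which the following holds. For each $i$ there are positive semidefinite operators $\tau^{(i)}_{c_{-i}}$ on $R_i$, of total trace one, such that the numbers
\[
\gamma_i^2:=\sum_c\dist\big(W_i\rho_cW_i^*,\ \hat\sigma_{c_i}\otimes\tau^{(i)}_{c_{-i}}\big)^2
\]
satisfy $\Ex_i\gamma_i^2=O(\eta)$.
\end{lemma}

\begin{proof}
Let $F_i=R_iC_{-i}$, and let $\tau^{(i)}$ be the state of $X_iA_iBF_i$ after $W_i$ is applied. Put
\[
h_i=H(A_i|X_iB)_{\Theta_i},\qquad \ell_i=\Ex\log\frac1{\nu(X_i)}.
\]
These numbers do not depend on $p$ or $q$. For sets $S\subseteq U\subseteq[n]$, define
\begin{align*}
\Phi(S,U)&=\sum_{j\in S}h_j+\sum_{j\in U}\ell_j-H(A_SX_U|R)\\
&=\Big(\sum_{j\in S}h_j-H(A_S|X_UR)\Big)+D(\rho_{X_UR}\,\|\,\nu^{\otimes U}\otimes\rho_R).
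\end{align*}
Strong subadditivity and data processing give
\[
H(A_S|X_UR)\le\sum_{j\in S}H(A_j|X_jR)\le\sum_{j\in S}h_j,
\]
so $\Phi(S,U)\ge0$. Let $\Psi(p,q)=\Ex\Phi(S,U)$, where $S$ is the set of coordinates whose answer is kept in $C$, and $U$ is the set whose question is kept. Then $\Psi$ is a polynomial, it is nonnegative for $0\le p\le q\le1$, and $\Psi(0,1)=O(\eta n)$ by hypothesis.

We differentiate $\Psi$ with the product rule and then use the chain rule for entropy. In the $i$th summand below, $S$ and $U$ are sampled on $[n]\setminus\{i\}$:
\begin{align*}
\partial_q\Psi&=\sum_i\Ex\big[\Phi(S,U\cup\{i\})-\Phi(S,U)\big]\\
&=\sum_i\big(\ell_i-H(X_i|C_{-i}R)\big)=\sum_iD\big(\tau^{(i)}_{X_iBF_i}\,\big\|\,\nu\otimes\tau^{(i)}_{BF_i}\big),\\
\partial_p\Psi&=\sum_i\Ex\big[\Phi(S\cup\{i\},U\cup\{i\})-\Phi(S,U\cup\{i\})\big]\\
&=\sum_i\big(h_i-H(A_i|X_iC_{-i}R)\big)=\sum_iI(A_i;F_i|X_iB).
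\end{align*}
By Lemma~\ref{lem:factor} and (D1), the first identity implies
\begin{equation}\label{eq:dq}
\sum_i\dist\big(\tau^{(i)},\Theta\otimes\tau^{(i)}_{F_i}\big)^2=O(\partial_q\Psi+\eta n).
\end{equation}
We have $I(A_i;F_i|X_iB)\le I(X_iA_iB;F_i)$, and $X_iA_iB$ has constant dimension. So Lemma~\ref{lem:MI} and~\eqref{eq:dq} give
\begin{equation}\label{eq:transport}
\partial_p\Psi\le L\,(\partial_q\Psi+\eta n)\qquad\text{for all }0\le p\le q\le1,
\end{equation}
where $1\le L=O(\log(1/\eta))$ does not depend on $p$ or $q$.

Fix $p=1/(2L+2)$, so that $1-Lp=p+1/2$. By~\eqref{eq:transport}, the function $u\mapsto\Psi(u,1-Lu)$ has derivative at most $L\eta n$ on $[0,p]$. Therefore
\[
\Psi(p,p+1/2)\le\Psi(0,1)+pL\eta n=O(\eta n).
\]
Since $\Psi(p,p)\ge0$, the mean value theorem gives $q\in(p,p+1/2)$ with $\partial_q\Psi(p,q)=O(\eta n)$. For this choice, the left side of~\eqref{eq:dq} is $O(\eta n)$. Let $\tau^{(i)}_{c_{-i}}$ be the blocks of $\tau^{(i)}_{F_i}$. Applying the erasure to $X_iA_i$ and using (D3) proves the lemma.
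\end{proof}

\subsection{Avoiding swaps using square roots}

An \emph{ensemble} $\ens\alpha=(\alpha_c)_c$ on $R$ is a finite family of positive semidefinite operators whose sum $\alpha$ is a state. Put $K_c=\alpha_c^{1/2}\alpha^{-1/2}$, with the inverse taken on the support. Then
\begin{equation}\label{eq:K}
\sum_cK_c^*K_c\le\Id,\qquad K_c\alpha^{1/2}=\alpha_c^{1/2},\qquad \sum_cK_c\alpha K_c^*=\alpha .
\end{equation}
Regard a matrix on $R$ as a vector in $R\otimes\bar R$, with $R$ carrying the row index. Define
\[
\Xi_m(\ens\alpha)=\sum_{c(1),\ldots,c(m)}\big(K_{c(1)}\cdots K_{c(m)}\,\alpha^{1/2}\big)\otimes|c(1),\ldots,c(m)\rangle .
\]
We call the last register the \emph{record}. By the third identity in~\eqref{eq:K}, the reduced state of $\Xi_m(\ens\alpha)$ on $R$ is $\alpha$ for every $m$. The definition also gives, for every isometry $W$ and every second ensemble $\ens\beta$,
\begin{equation}\label{eq:functor}
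\Xi_m(W\ens\alpha W^*)=(W\otimes\bar W)\,\Xi_m(\ens\alpha),\qquad \Xi_m(\ens\alpha\otimes\ens\beta)=\Xi_m(\ens\alpha)\otimes\Xi_m(\ens\beta).
\end{equation}
Here $\bar W$ is the complex conjugate of $W$, and $\ens\alpha\otimes\ens\beta=(\alpha_c\otimes\beta_{c'})_{c,c'}$.

\begin{lemma}\label{lem:stable}
If two ensembles satisfy $\sum_c\dist(\alpha_c,\beta_c)^2\le\gamma^2$, then $\|\Xi_m(\ens\alpha)-\Xi_m(\ens\beta)\|\le4m\gamma$ for all $m\ge1$.
\end{lemma}

\begin{proof}
Let $K=\sum_cK_c\otimes|c\rangle$, and define $K'$ in the same way from $\ens\beta$. Both are contractions. We have $\Xi_{m+1}(\ens\alpha)=K\Xi_m(\ens\alpha)$, and likewise for $\ens\beta$. By (D3), $\|\alpha^{1/2}-\beta^{1/2}\|\le\sqrt2\gamma$. Because $\Xi_m(\ens\alpha)$ has reduced state $\alpha$,
\[
\|(K-K')\Xi_m(\ens\alpha)\|=\|(K-K')\alpha^{1/2}\|\le\|K\alpha^{1/2}-K'\beta^{1/2}\|+\|\beta^{1/2}-\alpha^{1/2}\|\le(1+\sqrt2)\gamma .
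\]
So the distance is at most $\sqrt2\gamma$ when $m=0$, and each step adds at most $(1+\sqrt2)\gamma$.
\end{proof}

For the ideal ensemble $\hat{\ens\sigma}$, a long enough record contains the partner of $B$.

\begin{lemma}\label{lem:decode}
Let $0<p\le1/4$. There are $m=O(p^{-1}\log(1/\eta))$, an isometry $\Gamma$ from the record to $Q\otimes J_0$, and a unit vector $\chi$, such that
\[
\|\Gamma\,\Xi_m(\hat{\ens\sigma})-\varphi_{BQ}\otimes\chi_{\bar BJ_0}\|\le\sqrt\eta .
\]
\end{lemma}

\begin{proof}
The operators $K_c$ of $\hat{\ens\sigma}$ define the channel $\cT=(1-p)\,\mathrm{id}+p\,\cT_0$ on $B$. Here $\cT_0$ has Kraus operators $\Lambda_{s,a}=\sqrt{\nu(s)}\,\sigma_{s,a}^{1/2}\sigma^{-1/2}$. It depends only on the game and the reference strategy, and it fixes $\sigma$.

Suppose $\cT_0^*(Z)=Z$. Then $Z^*$ is also fixed, and
\[
\sum_{s,a}\tr\big(\sigma\,[Z,\Lambda_{s,a}]^*[Z,\Lambda_{s,a}]\big)=\tr\big(\sigma\,(\cT_0^*(Z^*Z)-Z^*Z)\big)=0 .
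\]
Since $\sigma$ is invertible, $Z$ commutes with every $\Lambda_{s,a}$. The same holds for $Z^*$. So $Z$ commutes with every $\Lambda_{s,a}^*\Lambda_{s,a}=\nu(s)\Pi_{s,a}$, and is a scalar.

The powers of a channel are bounded, so $1$ is a simple eigenvalue of $\cT_0$, and all eigenvalues lie in the unit disc. Hence $\cT_1=(\mathrm{id}+\cT_0)/2$ has $1$ as a simple eigenvalue, and its other eigenvalues have modulus less than one. Thus $\cT_1^j$ is within $O(\theta^j)$ of the channel $Z\mapsto\tr(Z)\sigma$, for a constant $\theta<1$. The choice of norm is immaterial, since $\dim B$ is a constant. Expanding $\cT^m=((1-2p)\,\mathrm{id}+2p\,\cT_1)^m$ binomially shows that $\cT^m$ is within $O((1-2p(1-\theta))^m)$ of the same channel.

The reduced state of $\Xi_m(\hat{\ens\sigma})$ on $B\bar B$ is obtained by applying $\cT^m$ to the $B$ half of the vector $\sigma^{1/2}$. For a suitable $m=O(p^{-1}\log(1/\eta))$ it is within $\eta$ of $\sigma\otimes\sigma$ in trace norm. The latter state has a purification $\varphi_{BQ}\otimes\chi_{\bar BJ_0}$, with $J_0$ as large as we like. Now use (D1) and (D4).
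\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extract}]
Take $p,q$ from Lemma~\ref{lem:rates} and $m,\Gamma$ from Lemma~\ref{lem:decode}, so that $m=O(\log^2(1/\eta))$. Let $\ens\rho=(\rho_c)_c$. Both $\psi$ and $\Xi_m(\ens\rho)$ purify $\rho_R$. So an isometry on $\cH$ maps $\psi$ to $\Xi_m(\ens\rho)$, tensored with a fixed vector that we omit.

The record holds $m$ strings of length $n$. Regroup it into $n$ registers, the $i$th of which holds $c(1)_i,\ldots,c(m)_i$. Apply $\Gamma$ to each register, and call its first output $Q_i$. This defines $V$.

Fix $i$. Applying the isometry $\bar W_i$ to $\bar R$ does not change the norm that we have to bound. By~\eqref{eq:functor} and Lemmas~\ref{lem:rates} and~\ref{lem:stable},
\[
\big\|(W_i\otimes\bar W_i)\,\Xi_m(\ens\rho)-\Xi_m(\hat{\ens\sigma})\otimes\Xi_m(\ens\tau^{(i)})\big\|\le4m\gamma_i ,
\]
where $\ens\tau^{(i)}=(\tau^{(i)}_{c_{-i}})$. The factor $\Xi_m(\hat{\ens\sigma})$ lives on $B$, $\bar B$ and the $i$th register. The copies of $\Gamma$ on the other registers act only on the second factor. Lemma~\ref{lem:decode} therefore gives
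\[
\big\|(\Id-\varphi\varphi^*)_{BQ_i}(V\otimes W_i)\psi\big\|\le4m\gamma_i+\sqrt\eta .
\]
Squaring and averaging over $i$ gives $O(m^2\eta)$.
\end{proof}

\subsection{Removing the other questions using expansion}

We return to a strategy for $G^{\otimes n}$ as in Theorem~\ref{thm:main}. Let $\eps_{i,z}\ge0$ be the deficit of $\cS_{i,z}$. Its mean is at most $\eps$, so $\Ex f(\eps_{i,z})\le\eta$ by concavity. Put
\[
\Delta_i(z,z')=\sum_{t,s,a}\big\|(M^t_{i,z;s,a}-M^t_{i,z';s,a})\psi\big\|^2 .
\]

\begin{lemma}\label{lem:global}
For independent $z$ and $z'$, we have $\Ex_{i,z,z'}\Delta_i(z,z')=O(\eta)$.
\end{lemma}

\begin{proof}
Fix $i,t,s,a$. The vector $g(z^t)=M^t_{i,z;s,a}\psi$ depends only on $z^t$. The vector $g'(z^{-t})=r^t_{s,a}(M_{i,z})\psi$ depends only on $z^{-t}$. By Lemma~\ref{lem:single}(b),
\[
\Ex_z\|g(z^t)-g'(z^{-t})\|^2=O\big(\Ex_zf(\eps_{i,z})\big).
\]
Let $\tilde z^t$ be a conditionally independent copy of $z^t$ given $z^{-t}$. By the triangle inequality, $\Ex\|g(z^t)-g(\tilde z^t)\|^2$ is at most four times the left side.

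The move from $z^t$ to $\tilde z^t$ is one step of the walk of player $t$, taken independently in all $n-1$ coordinates. The transition operator of that walk is the product of a conditional expectation and its adjoint, so its eigenvalues lie in $[0,1]$. By connectivity, all but one of them are at most $1-\lambda$, for a constant $\lambda>0$. The same is then true of every tensor power. The Poincar\'e inequality, applied to each entry of $g$, gives
\[
\Ex_{z,z'}\|g(z^t)-g(z'^t)\|^2\le\frac1\lambda\,\Ex\|g(z^t)-g(\tilde z^t)\|^2 .
\]
Sum over $t,s,a$ and average over $i$.
\end{proof}

\subsection{Finishing the proof}

We combine the players in a form that will also serve for Theorem~\ref{thm:threshold}. For a strategy $\cS=(\psi,M)$ for $G$, let
\[
\st^t(\cS)=\bigoplus_{s,a}\nu^t(s)\,\tr_{\cH^t}\big(M^t_{s,a}\psi\psi^*M^t_{s,a}\big)
\]
be the joint state of player $t$'s question, their answer, and $R^t$.

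\begin{lemma}\label{lem:assemble}
Let $G$ be $f$-rigid and $0<\eta\le1/2$. Let $\cS_i=(\psi,M_i)$, for $i\in[n]$, be strategies for $G$ on a common state, whose deficits satisfy $\Ex_if(\eps_i)=O(\eta)$. Suppose that for each $t$ there is a state $\rho^t$ on $XAR^t$, classical on $X\in(\X^t)^n$ and $A\in(\A^t)^n$, with the same marginal on $R^t$ as $\psi$, such that
\[
D\big(\rho^t_{XR^t}\,\|\,(\nu^t)^{\otimes n}\otimes\rho^t_{R^t}\big)=O(\eta n),\qquad \Ex_i\dist\big(\rho^t_{X_iA_iR^t},\st^t(\cS_i)\big)^2=O(\eta).
\]
Then there are local isometries $V$ with $\Ex_i\err_i(\cS_i,V)=O(\eta\log^4(1/\eta))$.
\end{lemma}

\begin{proof}
Fix $t$, and let $W_i$ be the isometry given by Lemma~\ref{lem:single}(a) for $\cS_i$. By the first relation there and (D2), applying $W_i$ to $\st^t(\cS_i)$ and discarding $R_i$ leaves a state within $O(\sqrt{f(\eps_i)})$ of $\Theta$. By (D3) and the triangle inequality, $\rho^t$ satisfies the hypotheses of Proposition~\ref{prop:extract}. Let $V^t$ be the resulting isometry, and put
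\[
\beta_{t,i}=\sqrt{f(\eps_i)}+\big\|(\Id-\varphi^t\varphi^{t*})_{B^tQ^t_i}(V^t\otimes W_i)\psi\big\| .
\]
The second relation in Lemma~\ref{lem:single}(a), followed by~\eqref{eq:mirror}, gives
\[
(V^t\otimes W_i)M^t_{i;s,a}\psi\ \approx_{\beta_{t,i}}\ T^t_{s,a}(V^t\otimes W_i)\psi\ \approx_{\beta_{t,i}}\ P^t_{s,a}(V^t\otimes W_i)\psi ,
\]
where $P^t_{s,a}$ acts on $Q^t_i$. Removing the isometry $W_i$ from both ends gives $V^tM^t_{i;s,a}\psi\approx_{\beta_{t,i}}P^t_{s,a}V^t\psi$. This holds for every $t$, so Lemma~\ref{lem:single}(c) yields $\err_i(\cS_i,V)=O(\sum_t\beta_{t,i}^2)$. Now average over $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $i$, choose $z_i$ in the support of $\mu^{\otimes(n-1)}$ to minimize $f(\eps_{i,z_i})+\Ex_z\Delta_i(z_i,z)$. By Lemma~\ref{lem:global}, the average of these minima is $O(\eta)$. Put $\cS_i=\cS_{i,z_i}$.

Let $\rho^t$ be the state of $XAR^t$ when player $t$ alone draws $X\sim(\nu^t)^{\otimes n}$ and measures according to the repeated strategy. The choice of measurement does not affect $R^t$, so the relative entropy in Lemma~\ref{lem:assemble} is zero. Also $\rho^t_{X_iA_iR^t}=\Ex_z\st^t(\cS_{i,z})$. For each $s,a$, apply (D2) to the vectors
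\[
\sum_z\sqrt{\Pr[z]}\,|z\rangle\otimes M^t_{i,z;s,a}\psi\qquad\text{and}\qquad\sum_z\sqrt{\Pr[z]}\,|z\rangle\otimes M^t_{i,z_i;s,a}\psi .
\]
This gives $\dist(\rho^t_{X_iA_iR^t},\st^t(\cS_i))^2\le2\Ex_z\Delta_i(z_i,z)$. So Lemma~\ref{lem:assemble} applies and provides $V$. The theorem follows by averaging the inequality
\[
\err_i(\cS_{i,z},V)\le2\,\err_i(\cS_i,V)+2\Delta_i(z_i,z).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:threshold}}

We condition on a small sample of coordinates, as in~\cite{Rao11,AY18}. We then obtain single-game strategies from Uhlmann's theorem, following Jain, Pereszl\'enyi and Yao~\cite{JPY14}. We may assume $\eps^4n\ge1$, since otherwise the claimed success probability is negative.

\subsection{The protocol}

Let $l=\lceil\eps^2n\rceil$ and $b=\prod_t|\X^t||\A^t|$. The players act as follows.
\begin{enumerate}
\item Each player prepares their own $n$ questions in superposition, and measures coherently into an answer register. Since $G$ is free, reading all these registers would reproduce one play of $G^{\otimes n}$.
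\item With shared randomness they choose $l$ independent uniform coordinates. They read and announce their questions and answers in these coordinates.
\item They declare success if the transcript has three properties:
\begin{enumerate}
\item[(i)] the mean payoff on the sample is at least $\val(G)-2\eps$;
\item[(ii)] given the transcript, the probability that this mean differs from the score by more than $\eps$ is at most $\eps$;
\item[(iii)] given the chosen coordinates, the announced values have probability $\pi\ge(eb)^{-l}$.
\end{enumerate}
\end{enumerate}
By Hoeffding's inequality, the sample mean differs from the score by more than $\eps$ with probability at most $\zeta=2e^{-2\eps^2l}$. So (i) holds with probability at least $\kappa-\zeta$, and (ii) fails with probability at most $\zeta/\eps$. There are at most $b^l$ possible announcements, so (iii) fails with probability at most $e^{-l}$. The success probability is therefore at least $\kappa-5\eps^{-1}e^{-\eps^4n}$.

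\subsection{Extraction from the conditioned state}

Fix a successful transcript, and let $\psi'$ be the resulting state. From now on $\cH^t$ includes player $t$'s question and answer registers. By (i) and (ii), reading these registers in $\psi'$ gives expected score at least $\val(G)-4\eps$. We verify the hypotheses of Lemma~\ref{lem:assemble}.

Let $\rho^t$ be the state of $XAR^t$ obtained by reading player $t$'s registers in $\psi'$. Before step 2, $X$ is independent of $R^t$. Projecting onto the other players' announcements acts only on $R^t$, and leaves the operator $(\nu^t)^{\otimes n}\otimes\beta$ on $XR^t$, with $\tr\beta\le1$. Player $t$'s own announcement is an event determined by $X$ and $A$. Hence
\[
\rho^t_{XR^t}\le\pi^{-1}\,(\nu^t)^{\otimes n}\otimes\frac{\beta}{\tr\beta}.
\]
The relative entropy of $\rho^t_{XR^t}$ with respect to the product state on the right is at most $\log(1/\pi)$. Replacing $\beta/\tr\beta$ by the true marginal can only decrease it. So
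\begin{equation}\label{eq:cond}
D\big(\rho^t_{XR^t}\,\|\,(\nu^t)^{\otimes n}\otimes\rho^t_{R^t}\big)\le\log(1/\pi)=O(\eps^2n).
\end{equation}
Put $u_i^2=\sum_tD(\rho^t_{X_iR^t}\|\nu^t\otimes\rho^t_{R^t})$. Since $H(X|R^t)\le\sum_iH(X_i|R^t)$, the bound~\eqref{eq:cond} implies $\Ex_iu_i^2=O(\eps^2)$.

Let $\mathsf X^t_{i,s}$ project onto player $t$'s $i$th question being $s$, and let $\mathsf A^t_{i,a}$ project onto their $i$th answer being $a$. By (D1) and (D4), there are unitaries $Z^t_{i,s}$ on $\cH^t$ with
\[
\sqrt{\nu^t(s)}\,Z^t_{i,s}\psi'\approx_{u_i}\mathsf X^t_{i,s}\psi' .
\]
Define $\cS_i=(\psi',M_i)$ by the projective measurements $M^t_{i;s,a}=(Z^t_{i,s})^*\mathsf A^t_{i,a}Z^t_{i,s}$. Then
\begin{equation}\label{eq:simulate}
\sqrt{\nu^t(s)}\,Z^t_{i,s}M^t_{i;s,a}\psi'\approx_{u_i}\mathsf A^t_{i,a}\mathsf X^t_{i,s}\psi' .
\end{equation}
By (D2), this gives $\dist(\rho^t_{X_iA_iR^t},\st^t(\cS_i))=O(u_i)$.

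Finally, apply~\eqref{eq:simulate} one player at a time and use $\mu=\prod_t\nu^t$. For every question tuple $x$ and answer tuple $a$ of $G$,
\[
\mu(x)\,\Big\|\bigotimes_tM^t_{i;x^t,a^t}\,\psi'\Big\|^2=\Big\|\bigotimes_t\mathsf A^t_{i,a^t}\mathsf X^t_{i,x^t}\,\psi'\Big\|^2+O(u_i).
\]
So the expected payoff of $\cS_i$ is within $O(u_i)$ of the expected payoff in coordinate $i$ of $\psi'$. The deficits therefore satisfy $\Ex_i\eps_i\le4\eps+O(\Ex_iu_i)=O(\eps)$, and concavity gives $\Ex_if(\eps_i)=O(\eta)$. As $\eps^2\le\eta$, all the hypotheses of Lemma~\ref{lem:assemble} hold. The players know the transcript, so they can apply the isometries that the lemma provides for it. This proves the theorem.\qed

\appendix

\section{Proof of Corollary~\ref{cor}}\label{sec:cor}

In this appendix entropies are in bits, and $h_2$ is the binary entropy function. We write $\delta$ for a sufficiently large constant multiple of $\eps\log^4(1/\eps)$, and take $\eps$ small enough that $\delta\le1/2$. Note that $h_2(\delta)=O(\eps\log^5(1/\eps))$.

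\subsection{Entangled pairs}

For $0\le\alpha<2$ and $\pm1$-valued observables, the tilted CHSH expression is
\[
\mathcal I_\alpha=\alpha A_0+A_0B_0+A_0B_1+A_1B_0-A_1B_1 .
\]
We use the following theorem of Bamps and Pironio~\cite{BP15}. The maximum of $\langle\mathcal I_\alpha\rangle$ is $\sqrt{8+2\alpha^2}$. It is attained by
\[
\phi=\cos\theta\,|00\rangle+\sin\theta\,|11\rangle,\qquad A_0=\mathsf Z,\quad A_1=\mathsf X,\quad B_0,B_1=\cos\vartheta\,\mathsf Z\pm\sin\vartheta\,\mathsf X,
\]
where $\mathsf X,\mathsf Z$ are Pauli matrices and $\tan\vartheta=\sin2\theta=\sqrt{(4-\alpha^2)/(4+\alpha^2)}$. Moreover, every pure projective strategy within $\eps$ of the maximum satisfies~\eqref{eq:usual} with $\gamma=\sqrt\eps$, with a constant depending on $\alpha$.

The reduced states of $\phi$ are invertible, and each player's two observables do not commute. So this is a reference strategy. With uniform questions $x,y\in\{0,1\}$ and answers $a,b\in\{\pm1\}$, the payoff
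\[
w=\frac12+\frac14\Big((-1)^{xy}ab+\frac\alpha2\,(1-x)\,a\Big)\in[0,1]
\]
has expectation $\frac12+\frac1{16}\langle\mathcal I_\alpha\rangle$. The ordinary CHSH game is won with probability $\frac12+\frac18\langle\mathcal I_0\rangle$. All these games are free and $f$-rigid for a linear $f$, so both theorems apply. As $\alpha$ ranges over $[0,2)$, the angle $\theta$ ranges over $(0,\pi/4]$. This covers all pure entangled two-qubit states up to local unitaries.

\subsection{Distillable entanglement}

Run the protocol of Theorem~\ref{thm:threshold}. On success, apply an independent random Pauli operator to each pair, the same operator on both halves. This preserves each pair's fidelity, and makes the state a mixture of tensor products of Bell states. On average, at most $\delta n$ of the $n$ Bell labels differ from the EPR label. By subadditivity and concavity, the state has entropy at most $n(h_2(\delta)+\delta\log_23)$. Each player's marginal has entropy $n$.

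The hashing inequality~\cite{DW05} says that the distillable entanglement of a bipartite state is at least the entropy of one marginal minus the joint entropy. Here this is at least $n(1-h_2(\delta)-\delta\log_23)$. Given many copies of the original state, run the protocol on each and distill from the successful copies. This gives item 2.

\subsection{Randomness}

Let $V$ be given by Theorem~\ref{thm:main}. Let $X$ and $A$ be the first player's questions and actual answers. Let the second player apply $V^2$ and measure $Q^2_i$ in the $\mathsf Z$ basis if $X_i=0$, and in the $\mathsf X$ basis if $X_i=1$. Call the result $\tilde A$. Let $\tilde A'$ be the result of using the opposite basis in every coordinate instead.

The uncertainty relation of~\cite{BCCRR10}, for these two mutually unbiased bases of $n$ qubits, states that
\[
H(\tilde A\,|\,E,X=x)+H(\tilde A'\,|\,Q^1_1\cdots Q^1_n,X=x)\ge n
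\]
for every $x$. Measuring $Q^1_i$ in the matching basis predicts $\tilde A'_i$, with error probability at most the infidelity of the $i$th pair. By Fano's inequality the second term is at most $nh_2(\delta)$. So $H(\tilde A|XE)\ge n-nh_2(\delta)$. This entropy does not depend on what the first player does.

Let $\tilde P_{s,a}$ be the projections defining $\tilde A_i$. Given the questions,
\[
\Pr[A_i\ne\tilde A_i]=\sum_a\big\|(\Id-\tilde P_{x_i,a})\,V M^1_{i,z;x_i,a}\psi\big\|^2=O\big(\err_i(\cS_{i,z},V)\big),
\]
because $(\Id-\tilde P_{s,a})P^1_{s,a}\phi=0$. Fano's inequality now gives $H(\tilde A|A)\le nh_2(\delta)$. Hence
\[
H(A|XE)\ge H(\tilde A|XE)-H(\tilde A|A)\ge n-2nh_2(\delta).
\]
In the actual game the second player's questions are independent of $AXE$, so conditioning on them changes nothing. This proves item 3.

\end{document}
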